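# The sharp decay exponent for waves with Hölder damping on the two-torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the worst polynomial decay exponent of the damped wave equation on $\mathbb T^2$ over all nonzero dampings $W\ge0$ of class $C^\beta$. It is $(\beta+2)/(\beta+3)$ for $\beta\ge(\sqrt5-1)/2$, and $1/(2-\beta)$ below this threshold. In particular, every smooth damping gives decay $t^{-1+\varepsilon}$. We also show that the Anantharaman–Léautaud exponent $1/2$ for bounded damping is optimal: it is the exact exponent for the indicator of a generic measurable set.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$. A *damping* is a nonzero $W\in L^\infty(\mathbb T^2)$ with $W\geq 0$. We ask for which $\alpha$ all solutions of $\partial_t^2u-\Delta u+W\partial_tu=0$ satisfy
$$\|\nabla u(t)\|+\|\partial_tu(t)\|\le Ct^{-\alpha}\big(\|u(0)\|_{H^2}+\|\partial_tu(0)\|_{H^1}\big),\qquad t\ge1. \tag{1}$$
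Unlabelled norms are $L^2$ norms. Let $\alpha(W)$ be the supremum of these $\alpha$.

For $q>0$ the operator $P_W(q)=-\Delta-q^2+iqW$ is invertible. Put $\mathcal R_W(q)=\|P_W(q)^{-1}\|_{L^2\to L^2}$. By [BT] and [AL, Proposition 2.4],
$$(1)\text{ holds}\iff \mathcal R_W(q)=O(q^{1/\alpha-1})\text{ as }q\to\infty. \tag{2}$$

### Previous results

*Arbitrary damping.* Anantharaman and Léautaud [AL] showed that Schrödinger observability implies (1) with $\alpha=1/2$. By Burq–Zworski [BZ], this applies to every damping. Whether this rate is optimal on the torus is Question 3 of [AL]; see also [K3]. Deng [De] recently improved $O(t^{-1/2})$ to $o(t^{-1/2})$, leaving the exponent open. To my knowledge, the slowest known bounded example was the indicator of a strip, with exponent $2/3$ (Nonnenmacher's appendix to [AL], and Stahn [St]).

*Model profiles.* Suppose $W$ depends only on $x$, equals $(|x|-a)_+^\beta$ near a strip, and is bounded below elsewhere. Kleinhenz [K1] proved
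$$\tfrac{\beta+2}{\beta+4}\le\alpha(W)\le\tfrac{\beta+2}{\beta+3}.$$
Datchev and Kleinhenz [DK] showed that the upper value is attained.

*Regular damping.* Other improvements on $1/2$ assume additional structure, such as $|\nabla W|\le CW^{1-\varepsilon}$ or a prescribed profile [BH, AL, Su, K4, DKP]. Whether decay $t^{-1+\varepsilon}$ holds without such conditions was raised in [BH], and [AL] singles out smooth dampings vanishing like $e^{-1/x}\sin^2(1/x)$. For $y$-invariant sums of squares of smooth functions, [K2] obtains $\alpha(W)\ge4/5$.

### New results

For $\beta=k+s$ with $k\in\mathbb N_0$ and $0<s\le1$, write $C^\beta=C^{k,s}$. The class $C^0$ consists of the continuous functions. Let $\beta_*=(\sqrt5-1)/2$.

**Theorem 1.** *For every $\beta\ge0$,*
$$\inf\{\alpha(W):W\in C^\beta(\mathbb T^2)\text{ a damping}\}=\begin{cases}\dfrac1{2-\beta},&0\le\beta\le\beta_*,\\[2mm] \dfrac{\beta+2}{\beta+3},&\beta\ge\beta_*.\end{cases}$$
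*For $\beta>\beta_*$, every $C^\beta$ damping satisfies (1) at the endpoint $\alpha=\frac{\beta+2}{\beta+3}$.*

**Theorem 2.** *There is a measurable $S\subset\mathbb T^2$ with $\alpha(1_S)=1/2$. Such sets are residual in the space of measurable sets with the metric $|S\triangle S'|$.*

**Corollary 3.** *Every smooth damping satisfies (1) for all $\alpha<1$.*

The corollary is sharp whenever a geodesic misses $\operatorname{supp}W$, by [AL, Theorem 2.5].

Thus the example of [K1] is extremal in the whole class $C^\beta$ exactly when $\beta\ge\beta_*$. For $0<\beta\le\beta_*$ we do not decide whether (1) always holds at the endpoint exponent.

Theorem 1 follows from the next two statements, together with (2), the example of [K1], and [AL, BZ] for $\beta=0$. Note that $\beta_*$ solves $1-\beta=1/(\beta+2)$.

**Theorem A.** *Let $W\in C^\beta$ be a damping, $\beta>0$. If $1-\beta<\gamma<1$ and $\gamma\ge1/(\beta+2)$, then $\mathcal R_W(q)=O(q^\gamma)$.*

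**Theorem B.** *Let $0\le\beta<1$ and $\varepsilon>0$. There are a damping $W\in C^\beta$ and $q_k\to\infty$ with $\mathcal R_W(q_k)\ge q_k^{1-\beta-\varepsilon}$.*

Sections 2–3 prove Theorem A. Sections 4–5 are independent of them and prove Theorems B and 2.

## 2. A one-dimensional lemma

**Lemma 4.** *Fix a circle $\mathbb R/T\mathbb Z$, an interval $I_0$ in it, and constants $C_0,n_0$. Consider sequences, with the index suppressed, of positive numbers $d,\varepsilon\to0$, real numbers $E$, continuous functions $V\ge0$, and functions $v\in H^2$ and $f,g,h\in L^2$ with $h\ge0$. Assume:*

1. *$V\ge1$ on $I_0$, and on each interval of length $2d$, $V$ is uniformly within $C_0d^{-2}$ of a polynomial of degree at most $n_0$;*
2. *$-v''-Ev=f+g$, with $\|v\|=O(1)$ and $\|f\|=o(1)$;*
3. *$|g|\le\sqrt V\,h$ and $\sqrt V\,|v|\le h+\varepsilon$, with $\|h\|^2=o(d)$.*

*Then $\|v\|\to0$.*

*Proof.* Treating real and imaginary parts separately, we may assume $v,f,g$ are real. Since $|gv|\le h(h+\varepsilon)$,
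$$\|v'\|^2=E\|v\|^2+o(1).$$
This settles the case $E\le-1$. So assume $E>-1$ and put $\omega=\sqrt{E+2}$.

Partition the circle into intervals of equal length $r\in[d/(2\omega),d/\omega]$. Then $\omega r\to0$ and $\|h\|^2=o(\omega r)$. In the spirit of Fefferman–Phong [Fe], call an interval *heavy* if $\max V\ge(3C_0+2)r^{-2}$ on it, and *light* otherwise. Hypothesis 1 and equivalence of norms on polynomials give two facts:

- Each heavy $I$ contains an interval $I'$ with $|I'|\asymp r$ on which $V\ge r^{-2}$.
- On each light interval and its neighbours, $V\lesssim r^{-2}$.

For heavy $I$, Poincaré's inequality gives
$$\int_Iv^2\lesssim r^2\int_I\big((h+\varepsilon)^2+v'^2\big).$$
The sum over heavy intervals is $O(r^2\omega^2)=o(1)$. It remains to show that $v\to0$ uniformly on the light intervals.

Suppose instead that, along a subsequence, $|v(x_0)|\gtrsim1$ at a point of a light interval. Let $J$ run from $x_0$ to the right endpoint of the next heavy interval. If there is no heavy interval, let $J=[x_0,x_0+T]$. In both cases $V\lesssim r^{-2}$ on $J$.

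Write $[w]=(w'^2+\omega^2w^2)^{1/2}$ and $A=[v](x_0)\gtrsim\omega$. Let $v_0$ solve $v_0''+Ev_0=0$ with the Cauchy data of $v$ at $x_0$. Since $|[w]'|\le2[w]+|w''+Ew|$, Gronwall's inequality gives, on $J$,
$$cA\le[v_0]\le CA,\qquad [v-v_0](x)\le C\int_{x_0}^x(|f|+|g|). \tag{3}$$
Let $J'$ be the maximal initial subinterval of $J$ on which $[v-v_0]\le cA/4$. We claim that
$$|\{x\in J':|v(x)|\le\tau\}|\lesssim\omega\tau/A\qquad(\tau>0). \tag{4}$$
This is trivial if $\omega\tau>cA/4$. Otherwise the set lies in $\{x\in J':\omega|v_0|\le cA/2\}$. That set has $O(\omega)$ components, and $|v'|\ge cA/2$ on each. This proves (4).

Use $\sqrt V\lesssim1/r$ where $|v|\le rA$, and $\sqrt V\le(h+\varepsilon)/|v|$ elsewhere. By (4), $\int_{J'\cap\{|v|>rA\}}v^{-2}\lesssim\omega/(rA^2)$. Hence
$$\int_{J'}|g|\lesssim\frac{\|h\|\sqrt{\omega r}}r+\frac{\|h\|^2}{rA}+\varepsilon\|h\|\sqrt{\frac\omega{rA^2}}=o(\omega)=o(A).$$
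By (3), $J'=J$ and $[v-v_0]=o(A)$ on $J$.

If there is no heavy interval, (4) gives $\|v\|_{L^2(I_0)}\gtrsim1$. This contradicts $|v|\le h+\varepsilon$ on $I_0$.

Otherwise $J$ contains one of the intervals $I'$. Because $\omega r\to0$, the vector $(v',\omega v)$ varies by $o(A)$ on $I'$. So either $|v'|\gtrsim A$ throughout $I'$, or $|v|\gtrsim A/\omega\ge Ar$ throughout $I'$. In both cases $\int_{I'}v^2\gtrsim A^2r^3\gtrsim\omega^2r^3$. But
$$\int_{I'}v^2\le r^2\int_{I'}(h+\varepsilon)^2=o(\omega r^3),$$
a contradiction. ∎

## 3. Proof of Theorem A

If the theorem fails, there are sequences $q\to\infty$, $u$ and $\delta$ with
$$\|u\|=1,\qquad\|P_W(q)u\|\le\delta,\qquad q^{-1}\le\delta=o(q^{-\gamma}).$$
Put $F=(-\Delta-q^2)u=P_W(q)u-iqWu$. Taking the imaginary part of $\langle P_W(q)u,u\rangle$ gives
$$\|\sqrt{qW}\,u\|^2\le\delta,\qquad\|F\|\lesssim\sqrt{q\delta}. \tag{5}$$
Fix $s$ with $1-\gamma<s<\min(\beta,1)$. Write $D=-i\nabla$.

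### Step 1. Reduction to one rational direction

Fix an open ball $B$ on which $W\ge c>0$. We use the standard propagation estimate [DZ, Appendix E]: if $a\in C_c^\infty(T^*\mathbb T^2\setminus0)$ and every geodesic issued from $\operatorname{supp}a$ meets $B$, then
$$\|a(z,D/q)u\|\lesssim\|u\|_{L^2(B)}+q^{-1}\|F\|+q^{-1}\|u\|\lesssim\sqrt{\delta/q}. \tag{6}$$

By (5), the Fourier mass of $u$ concentrates where $|D|/q\to1$. By compactness, it suffices for a contradiction to show that every $\theta\in S^1$ has a neighbourhood $\mathcal V\subset\mathbb R^2$ with $\|1_{\mathcal V}(D/q)u\|\to0$. For irrational directions this follows from (6).

For a rational direction, take orthonormal coordinates $(x,y)$ with $y$ along $\theta$, and lift to a finite cover $(\mathbb R/T\mathbb Z)^2$. Denote the dual variables by $(\xi,\eta)$. Fix $\chi\in C_c^\infty(-2,2)$ equal to $1$ near $[-1,1]$, and set
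$$\Lambda_k=\chi(D_x/k)\,\chi((D_y-q)/k).$$
Choose a closed rectangle $I_0\times I_1\subset B$. For a sufficiently small fixed $c_1\in(0,1/20)$, (6) gives
$$\|1_{I_0}(x)\Lambda_{4c_1q}u\|\lesssim\sqrt{\delta/q}. \tag{7}$$

Put $k_0=\sqrt{q/(2T)}$. Below, $k$ ranges over the numbers $2^ik_0$ in $[k_0/4,c_1q]$, and $k_1$ is the largest of them. We must prove $\|\Lambda_{k_1}u\|\to0$.

Call an operator *$k$-local* if its kernel is $O_L\big(k^2(1+k\operatorname{dist}(z,z'))^{-L}\big)$ for every $L$. The operator $\Lambda_k$ is $k$-local. The class is stable under composition and under multiplication by bounded functions. For $k$-local $A$,
$$W(z)\ge k^{-s}\ \Longrightarrow\ \sqrt{W(z)}\,|Au(z)|\le C\mathcal M(\sqrt Wu)(z)+O(q^{-\infty}), \tag{8}$$
where $\mathcal M$ is the Hardy–Littlewood maximal operator. Indeed, $W\ge W(z)/2$ on the ball about $z$ of radius $ck^{-s/\min(\beta,1)}$, and the kernel is $O(q^{-\infty})$ outside this ball.

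### Step 2. Large transverse frequencies

We claim that
$$\sup_x\|(\Lambda_{2k}-\Lambda_k)u(x,\cdot)\|_{L^2_y}^2\lesssim\delta k^{-s}. \tag{9}$$
Let $\chi_\pm=(\chi(\cdot/2)-\chi)1_{\mathbb R_\pm}$. Write $\Lambda_{2k}-\Lambda_k=A_++A_-+A_0$, where
$$A_\pm=\chi_\pm(D_x/k)\,\chi((D_y-q)/2k).$$

On the support of the symbol of $A_0$ we have $|\xi|\le2k$ and $k\le|\eta-q|\le4k$, so $|\xi^2+\eta^2-q^2|\ge qk/2$. By Bernstein's inequality in $x$, its contribution to (9) is $O(k\|F\|^2/(qk)^2)=O(\delta/(qk))$.

We treat $A=A_+$; the other sign is symmetric. Put
$$w=Au,\qquad X=\sup_x\|w(x,\cdot)\|_{L^2_y},\qquad\mathcal J(x)=\operatorname{Im}\int\bar w\,\partial_xw\,dy.$$

We first show that $kX^2\lesssim\sup|\mathcal J|$. Take a real Schwartz function $\phi$ with $\phi(0)=1$ and frequencies in $[-1/2,1/2]$. The function $\tilde w=\phi(k(x-x_0))w$ on $\mathbb R\times\mathbb R/T\mathbb Z$ has $x$-frequencies in $[k/2,5k]$. Bernstein's inequality and Plancherel's theorem give
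$$\|w(x_0,\cdot)\|^2\lesssim k\|\tilde w\|^2\lesssim\langle D_x\tilde w,\tilde w\rangle=\int_{\mathbb R}\phi(k(x-x_0))^2\mathcal J(x)\,dx\lesssim k^{-1}\sup|\mathcal J|.$$

Next we bound $\mathcal J$. We have $w=A\Lambda_{4c_1q}u$, and both $A$ and $k^{-1}\partial_xA$ are $k$-local. By (7), $w$ and $k^{-1}\partial_xw$ have $L^2$ norm $O(\sqrt{\delta/q})$ over the middle third of $I_0$. Hence $|\mathcal J(x')|\lesssim k\delta/q\le\delta$ at some point $x'$.

For $I=[x',x]$, the equation $(-\Delta-q^2)w=AF$ gives
$$\mathcal J(x)-\mathcal J(x')=-\operatorname{Im}\langle F,A^*1_IAu\rangle.$$
Insert $F=P_W(q)u-iqWu$. On $\{W\ge k^{-s}\}$, apply (8) to the $k$-local operator $A^*1_IA$. On $\{W<k^{-s}\}$, use $\|A^*1_IAu\|\lesssim X$. With (5), this yields
$$kX^2\lesssim\sup|\mathcal J|\lesssim\delta+\sqrt{q\delta k^{-s}}\,X.$$
Thus $X^2\lesssim\delta/k+q\delta k^{-2-s}\lesssim\delta k^{-s}$, which proves (9).

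Summing (9) over $k$ shows that it suffices to prove that $\Lambda_{k_0}u$ or $\Lambda_{k_0/4}u$ tends to zero.

### Step 3. The resonant mode

Let $\eta_0\in(2\pi/T)\mathbb Z$ be closest to $q$. Put
$$E=q^2-\eta_0^2,\qquad v(x)=\frac1T\int u(x,y)e^{-i\eta_0y}\,dy.$$
On the support of the symbol of $\Lambda_{k_0}$, all frequencies with $\eta\ne\eta_0$ satisfy $|\xi^2+\eta^2-q^2|\ge(\pi-2)q/T$.

If $|E|\ge k_0^2/2$, then $|\xi^2+\eta^2-q^2|\gtrsim q$ at every frequency of $\Lambda_{k_0/4}u$. So $\|\Lambda_{k_0/4}u\|\lesssim\|F\|/q\to0$.

Assume therefore that $|E|<k_0^2/2$. Then $\xi^2-E\gtrsim q$ for $|\xi|\ge k_0$, and so
$$\Lambda_{k_0}u=v(x)e^{i\eta_0y}+u',\qquad q\|u'\|^2\lesssim\|F\|^2/q\lesssim\delta.$$
It remains to prove $\|v\|\to0$. We apply Lemma 4 with
$$d=q^{-\gamma},\qquad W_1=(W-q^{\gamma-1})_+,\qquad V(x)=\frac qT\int W_1(x,y)\,dy.$$

The function $V$ is within $d^{-1}$ of $\frac qT\int W\,dy$, and $qd^\beta\le d^{-2}$. Taylor's theorem gives hypothesis 1.

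Let $f$ and $g$ be the $\eta_0$-th Fourier coefficients in $y$ of $P_W(q)u-iq(W-W_1)u$ and $-iqW_1u$, respectively. Then $-v''-Ev=f+g$, and $\|f\|\lesssim\delta+\sqrt{q^\gamma\delta}\to0$. This is hypothesis 2.

Suppose $W_1(z)>0$. Since $s>1-\gamma$, we have $W(z)\ge k_1^{-s}$ for large $q$. Let $k(z)$ be the least $k\ge k_0$ with $W(z)\ge k^{-s}$. Write
$$\Lambda_{k_0}=\Lambda_{k(z)}-\sum_{k_0\le k<k(z)}(\Lambda_{2k}-\Lambda_k)$$
and apply (8) to the first term. We obtain the pointwise bound
$$\sqrt{qW_1}\,|v|\lesssim\sqrt q\,|u'|+\mathcal M(\sqrt{qW}u)+\sum_{k\ge k_0}\sqrt{qk^{-s}}\,|(\Lambda_{2k}-\Lambda_k)u|+O(q^{-\infty}).$$
By (9), the $L^2_y$ norm of the sum is $O(\sqrt{\delta q^{1-s}})=o(1)$, uniformly in $x$.

Let $h(x)$ be a large constant times the $L^2_y$ norm of the first two terms on the right. Then $\|h\|^2\lesssim\delta=o(d)$ and $\sqrt V|v|\le h+o(1)$. Cauchy–Schwarz gives $|g|\le\sqrt Vh$. Thus hypothesis 3 holds, and Lemma 4 completes the proof. ∎

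## 4. Slow decay: reduction to one frequency

For a primitive vector $a_j\in\mathbb Z^2$, write $\pi_jz=a_j^\perp\cdot z$. We regard this both as a linear form on $\mathbb R^2$ and as a map $\mathbb T^2\to\mathbb T$.

**Proposition 5.** *For each integer $m\ge8$ there are primitive vectors $a_1,\dots,a_N$ and $\varepsilon_0>0$ with the following property. Let $\varepsilon>0$, and let $\mathcal F\subset\mathbb T^2$ be compact with $|\pi_j\mathcal F|<\varepsilon_0$ for all $j$. Then for arbitrarily large $q$ there are compact sets*
$$T_j\subset\mathbb T\setminus\pi_j\mathcal F,\qquad\Omega'\subset\Omega\subset\bigcap_j\pi_j^{-1}T_j,$$
*with $|T_j|<\varepsilon$ and $\operatorname{dist}(\Omega',\Omega^c)\ge q^{-1-1/m}$, such that*
$$\mathcal R_W(q)>\tau q^{1-7/m}$$
*for every $\tau\in(0,1]$ and every damping $W\le1$ that satisfies $\tau1_{\Omega'}\le W\le1_\Omega$ on $\Sigma=\bigcup_j\pi_j^{-1}T_j$.*

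*Proof of Theorem 2.* Let $\mathcal O_m$ be the family of sets $S$ for which there exist $q>m$ and $u\in H^2$ with
$$\|P_{1_S}(q)u\|<q^{-1+7/m}\|u\|.$$
This family is open, because $H^2\subset L^\infty$. It is also dense. Indeed, Proposition 5 with $\mathcal F=\emptyset$ and $\tau=1$ shows that $(S\setminus\Sigma)\cup\Omega\in\mathcal O_m$ for every $S$, and $|\Sigma|<N\varepsilon$.

The space of measurable sets modulo null sets is complete, so $\bigcap_m\mathcal O_m$ is residual and dense. Its members of positive measure have $\alpha(1_S)\le1/2$ by (2). The opposite inequality is [AL, BZ]. ∎

*Proof of Theorem B.* Fix $m\ge8$ with $8/m\le\varepsilon$. At stage $k\geq1$, apply Proposition 5 with $\mathcal F=\Omega_1\cup\dots\cup\Omega_{k-1}$ and $|T_j|<2^{-k}\varepsilon_0$. This gives $q_k,\Omega_k',\Omega_k$. Set
$$W_k=q_k^{-\beta-1/m}\big(1-q_k^{1+1/m}\operatorname{dist}(\cdot,\Omega_k')\big)_+.$$
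This function is supported in $\Omega_k$, and $\|W_k\|_{C^\beta}\le2q_k^{-(1-\beta)/m}$.

The earlier terms vanish on the current set $\Sigma$. Therefore
$$\mathcal R_{W_1+\dots+W_k}(q_i)>q_i^{1-\beta-8/m} \tag{10}$$
holds for $i=k$. Take $q_k>k$ so large that $\|W_k\|_{C^\beta}\le2^{-k}$ and that (10) persists for all $i<k$. This is possible because $\mathcal R_W(q_i)$ is continuous in $W\in L^\infty$. The same continuity shows that $W=\sum_kW_k\in C^\beta$ has the required property. ∎

## 5. Proof of Proposition 5

We construct a sum of standing waves $\sum_jv_j(\pi_jz)\cos(2\pi Ma_j\cdot z)$ carried by thin strips. On a set $Z$, the waves will cancel to high order at the points of $M^{-1}\mathbb Z^2$. Damping placed at those points absorbs very little, as in the Borrmann effect of X-ray diffraction. The main task, Lemma 10, is to show that a source of moderate size supported in $Z$ produces exactly the profiles $v_j$. The following lemma then gives the resolvent bound.

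**Lemma 6.** *If $(-\Delta-q^2)u=f+\sqrt{qW}\,g$, then*
$$\|u\|\le\mathcal R_W(q)\|f\|+\mathcal R_W(q)^{1/2}\big(\|g\|+\|\sqrt{qW}u\|\big).$$

*Proof.* Write $P=P_W(q)$ and $B=\sqrt{qW}$. For $\phi\in H^2$,
$$\|B\phi\|^2=|\operatorname{Im}\langle P^*\phi,\phi\rangle|\le\mathcal R_W(q)\|P^*\phi\|^2.$$
By duality, $\|P^{-1}B\|\le\mathcal R_W(q)^{1/2}$. Now use $Pu=f+B(g+iBu)$. ∎

### 5.1 A spline and a set of directions

Let $\psi\in C^{1,1}(\mathbb R)$ be the even function supported in $[-3,3]$ with
$$\psi(t)=\begin{cases}t^2,&0\le t\le1,\\ t^2-3(t-1)^2,&1\le t\le2,\\ (t-3)^2,&2\le t\le3.\end{cases}$$
It is quadratic on each of five *pieces*: $(-1,1)$, $\pm(1,2)$ and $\pm(2,3)$. For $|t|<1/4$ it satisfies five identities:
$$\begin{gathered}\psi(t+\tfrac34)-3\psi(t+\tfrac14)+3\psi(t-\tfrac14)-\psi(t-\tfrac34)=0,\\ \psi(t+s)=c_s\psi(t-\tfrac12)+c_s'\psi(t)+c_s''\psi(t+\tfrac12),\qquad s=\pm\tfrac32,\pm\tfrac52.\end{gathered} \tag{11}$$
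The coefficients are rational, since three distinct rational translates of $t^2$ span the quadratics over $\mathbb Q$. After clearing denominators and repeating terms, each identity has at most $r$ terms with coefficients $\pm1$. Fix such an absolute constant $r$.

**Lemma 7.** *There is a circle $|a|=R$ whose lattice points $\pm a_1,\dots,\pm a_N$ are all primitive, together with disjoint sets $J_1,\dots,J_r\subset\{1,\dots,N\}$ and rational weights $\omega_j>0$ for $j\in\bigcup J_\nu$, such that*
$$\sum_{j\in J_\nu}\omega_jp(a_j)=\frac1{2\pi R}\int_{|a|=R}p\qquad\text{for all $\nu$ and all polynomials $p$ of degree}\le m+2. \tag{12}$$

*Proof.* By Hecke's theorem [He], the arguments of Gaussian primes are equidistributed. Choose $k$ Gaussian primes with distinct prime norms and with arguments within $k^{-2}$ of $\pi/k$. Multiply them, conjugating any subset of the factors. The products have the same squarefree norm $R^2$, and their directions are $O(1/k)$-dense. All lattice points of squarefree norm are primitive.

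Let $L=2m+5$. Consider the $L$ real equations
$$\sum_{l=1}^L\omega_l=1,\qquad\sum_{l=1}^L\omega_l\theta_l^n=0\quad(1\le n\le m+2).$$
When the $\theta_l$ are the $L$-th roots of unity, the unique solution is $\omega_l=1/L$. So for nearby $\theta_l\in S^1$ the solution is unique and positive. It is rational if $R\theta_l\in\mathbb Z[i]$ for all $l$.

For large $k$ we can choose $r$ disjoint such families of lattice points. No two of the chosen points are antipodal, since $L$ is odd. ∎

Call $j$ *active* if $j\in\bigcup J_\nu$, and put $\omega_j=0$ otherwise. Set
$$H=8N,\qquad\varepsilon_0=\frac1{10N(N+1)},\qquad\Pi_\varrho=\{y\in\mathbb R^2:|\pi_jy|<\varrho\text{ for all }j\}.$$

A *relation* consists of a radius $\varrho\in\{\frac18,\frac12,1\}$ and pairs $(\sigma_\nu,s_\nu)\in\{0,\pm1\}\times H^{-1}\mathbb Z$, $1\le\nu\le r$, such that:

- each interval $(s_\nu-\varrho,s_\nu+\varrho)$ lies in one piece, and $s_\nu=0$ if $\sigma_\nu=0$;
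- $\sum_\nu\sigma_\nu\psi(s_\nu+t)=0$ for $|t|<\varrho$.

There are finitely many relations. Permuting the indices $\nu$, or reversing all signs, gives another relation.

We need two elementary inequalities. The first is a version of a classical fact about sums of plane waves; compare [PSS].

**Lemma 8.** *Let $\phi_1,\dots,\phi_N\in L^2(-\varrho,\varrho)$ and $\Phi=\sum_k\phi_k\circ\pi_k$. Each $\phi_j$ is within $C\|\Phi\|_{L^2(\Pi_\varrho)}$, in $L^2(-\varrho,\varrho)$, of a polynomial of degree at most $N$.*

*Proof.* The $a_k$ have equal lengths and are pairwise nonparallel. Hence $\Pi_\varrho$ contains a rectangle $\{|\pi_jy|<\varrho,\ |a_j\cdot y|<c\}$. The operator $\prod_{k\ne j}(a_k\cdot\nabla)$ sends $\Phi$ to a nonzero multiple of $\phi_j^{(N-1)}\circ\pi_j$.

Test against $\varphi(\pi_jy)\chi(a_j\cdot y)$, where $\chi\in C_c^\infty(-c,c)$ is fixed with integral one. For $\varphi\in H_0^{N-1}(-\varrho,\varrho)$, Poincaré's inequality gives
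$$\Big|\int\phi_j\varphi^{(N-1)}\Big|\le C\|\Phi\|_{L^2(\Pi_\varrho)}\|\varphi^{(N-1)}\|.$$
The functions $\varphi^{(N-1)}$ form the orthogonal complement of the polynomials of degree at most $N-2$. ∎

**Lemma 9.** *Let $X_1,\dots,X_N$ be pairwise independent random variables with $\mathbb P(X_j\notin U_j)\le5\varepsilon_0$. Let $\mathcal G$ be the event that $X_j\in U_j$ for all $j$. For real functions $f_j$, let $\mu_j$ and $\mathrm{Var}_j$ be the mean and variance of $f_j(X_j)$ conditional on $X_j\in U_j$. Then*
$$\Big(\sum_j\mu_j\Big)^2+\sum_j\mathrm{Var}_j\le4\,\mathbb E\Big[1_{\mathcal G}\Big(\sum_jf_j(X_j)\Big)^2\Big].$$

*Proof.* Put $\phi_0=\sum\mu_j$, $\phi_j=(f_j(X_j)-\mu_j)1_{X_j\in U_j}$, and $\Phi=\sum_{j=0}^N\phi_j$. On $\mathcal G$ we have $\Phi=\sum f_j(X_j)$. Pairwise independence gives
$$\mathbb E\Phi^2=\sum_{j=0}^N\mathbb E\phi_j^2,\qquad\mathbb E[1_{\mathcal G^c}\phi_j^2]\le5N\varepsilon_0\,\mathbb E\phi_j^2.$$
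Thus $\mathbb E[1_{\mathcal G^c}\Phi^2]\le5N(N+1)\varepsilon_0\,\mathbb E\Phi^2=\frac12\mathbb E\Phi^2$. Finally, $\mathbb E\phi_j^2\ge\frac12\mathrm{Var}_j$ for $j\ge1$. ∎

### 5.2 The profiles

Now fix $\mathcal F$ and $\varepsilon$. By the prime number theorem, we can choose an integer $K$ and distinct primes $K_1,\dots,K_N$, dividing no $\det(a_j,a_k)$ with $j\ne k$, such that
$$\frac{16H}{K_j}<\frac{\min(\varepsilon,\varepsilon_0)}{2m}\quad\text{for all }j,\qquad1\le\frac{K_j}{K\omega_j}\le1+\varepsilon_0\quad\text{for active }j.$$
Put
$$Q=\prod_jK_j,\qquad\lambda=H/Q,\qquad\Gamma_j=(K_j/Q)\mathbb Z/\mathbb Z\subset\mathbb T.$$

Let $b$ be a large integer, coprime to all the determinants, with $b\equiv-1\pmod Q$. **From now on $b\to\infty$, and constants may depend on everything chosen before $b$.**

A *cell of level $i$* is an interval $[nb^{-i},(n+1)b^{-i})$. For large $b$, choose unions $D_j$ and $U_{1,j}$ of level-one cells with the following properties.

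- $D_j$ contains $\Gamma_j+\lambda[0,16]$ and misses $\Gamma_j-\lambda[1,15]$. Its measure is independent of $j$ and at most $\varepsilon_0/m$.
- $U_{1,j}$ misses $\pi_j\mathcal F$ and has measure at least $1-4\varepsilon_0$. The number $\omega_j|U_{1,j}|/K_j$ is the same for all active $j$.

To arrange the second property, note that the cells missing $\pi_j\mathcal F$ have total measure at least $1-2\varepsilon_0$. For active $j$, take $|U_{1,j}|=\vartheta K_j/(K\omega_j)$, where $\vartheta\in[1-4\varepsilon_0,1-3\varepsilon_0]$ makes all these numbers multiples of $1/b$. Such a $\vartheta$ exists for large $b$ because the weights are rational.

Define
$$U_{i+1,j}=\{t\in U_{i,j}:b^it\notin D_j\}.$$
For $1\le i\le m$, the set $U_{i,j}$ is a union of level-$i$ cells, and
$$|U_{i,j}|=|U_{1,j}|(1-|D_j|)^{i-1}\ge1-5\varepsilon_0.$$
In particular,
$$\kappa_i=H\omega_j|U_{i,j}|/K_j\asymp1\quad\text{is independent of the active index }j. \tag{13}$$

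The *blocks of level $i$* in direction $j$ are the components of
$$\{t\in U_{i,j}:b^it\in\Gamma_j+\lambda[0,16]\}.$$
They are closed intervals of length $16\ell_i$, where $\ell_i=\lambda b^{-i}$. Blocks of different levels are disjoint. Let $T_j$ be the union of the blocks of levels $1,\dots,m$. Then $|T_j|<\varepsilon$ and $T_j\cap\pi_j\mathcal F=\emptyset$.

Set $v_j=0$ off $T_j$. On a level-$i$ block with left endpoint $t_0$, set
$$v_j(t_0+\ell_ix)=\omega_j\ell_i^2\big(\psi(x-12)-\psi(x-4)\big),\qquad0\le x\le16.$$
Thus near $x=8+4\sigma$, for $\sigma\in\{0,\pm1\}$, the profile is a scaled copy of $\sigma\psi$. The $v_j$ are bounded in $C^{1,1}$, and $\|v_j\|\gtrsim b^{-2}$ for active $j$.

Finally, define $E\asymp b^2$ by the balance condition
$$\sum_{i=1}^mb^{-2i}e_i=0,\qquad e_i=\kappa_i\big(E\ell_i^2\|\psi\|^2-\|\psi'\|^2\big). \tag{14}$$
Note that $e_i=O(1)$.

### 5.3 The set where the waves cancel

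For $x\in(H^{-1}\mathbb Z)^N$, put
$$\mathcal C(x)=\{\zeta\in Q^{-1}\mathbb Z^2/\mathbb Z^2:\pi_j\zeta\in\Gamma_j+\lambda x_j\text{ for all }j\}.$$
For $\zeta=n/Q$, the conditions read $a_k^\perp\cdot n\equiv Hx_k\pmod{K_k}$. By the Chinese remainder theorem, $\mathcal C(x)$ is a product of affine lines, one in each $(\mathbb Z/K_k)^2$. On the $k$-th line, $a_j^\perp\cdot n$ takes each value once if $j\ne k$. Consequently,
$$\pi_j\text{ maps the uniform measure on }\mathcal C(x)\text{ to the uniform measure on }\Gamma_j+\lambda x_j. \tag{15}$$

Let $Y_i\subset\mathbb T^2$ be the union of the following open sets, which we call *sites*. In each case, $x_j=8$ for the indices not mentioned.

- **Ordinary sites** (every $i$). For each relation, take $\mathcal C(x)+\lambda\Pi_\varrho$, with $x_j=8+4\sigma_\nu+s_\nu$ for $j\in J_\nu$.
- **Linking sites** ($i<m$). For $\nu\in\mathbb Z/r$ and $\sigma=\pm1$, take $\mathcal C(x)+(\lambda/b)\Pi_1$, with $x_j=8+4\sigma$ on $J_\nu$ and $x_j=-(8-4\sigma)$ on $J_{\nu+1}$.
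- **Terminal sites** ($i=m$). For $\sigma=\pm1$, take $\mathcal C(x)+\lambda\Pi_1$, with $x_j=8+4\sigma$ for all active $j$.

Define
$$Z=\bigcup_{i=1}^m\{z\in\mathbb T^2:b^iz\in Y_i,\ \pi_jz\in U_{i,j}\text{ for all }j\}.$$
This set is open, since $\pi_jY_i$ avoids $0$.

We record how linking sites behave. Let $\zeta=\zeta_*+\lambda y/b$ belong to one, with $\zeta_*\in\mathcal C(x)$ and $y\in\Pi_1$. Because $b\zeta_*=-\zeta_*$,
$$\pi_j\zeta\notin D_j,\qquad b\pi_j\zeta=-\pi_j\zeta_*+\lambda\pi_jy\in\Gamma_j+\lambda(8-4\sigma+\pi_jy)\qquad(j\in J_{\nu+1}). \tag{16}$$
So at the corresponding points $z\in Z$, $\pi_jz$ lies in a block of level $i+1$ for $j\in J_{\nu+1}$. For all other indices, and at all other sites, it lies in a block of level $i$. Its block coordinate is always in $[1,15]$.

For a polynomial $p$ of degree at most $m$, let
$$w_p(z)=\sum_jp(a_j)v_j(\pi_jz).$$
At a point of $Z$ coming from an ordinary site,
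$$w_p=\ell_i^2\sum_\nu\sum_{j\in J_\nu}\omega_jp(a_j)\,\sigma_\nu\psi(s_\nu+a_j^\perp\cdot y)=0.$$
Indeed, the functions $\sigma_\nu\psi(s_\nu+\cdot)$ agree on $(-\varrho,\varrho)$ with quadratics whose sum is zero, so (12) applies.

At a point coming from a linking site, (16) and (12) give
$$w_p=\sigma\ell_{i+1}^2\Big(\sum_{j\in J_\nu}-\sum_{j\in J_{\nu+1}}\Big)\omega_jp(a_j)(a_j^\perp\cdot y)^2=0.$$
These two identities hold on open sets, so $\nabla w_p=0$ there too.

At points coming from terminal sites, $w_p=O(\ell_m^2)$ and $\nabla w_p=O(\ell_m)$. Put $\ell=\ell_m/(2R)$. Since $\nabla^2w_p=O(1)$, we conclude that
$$|w_p(z)|\le C_p\ell^2\qquad\text{whenever }\operatorname{dist}(z,Z)\le3\ell. \tag{17}$$

### 5.4 The source

**Lemma 10.** *There is $c\in L^2(\mathbb T^2)$, vanishing off $Z$, with $\|c\|\lesssim b$ and*
$$\int_{\mathbb T^2}c\cdot(f\circ\pi_j)=\int_{\mathbb T}(v_j''+Ev_j)f\qquad\text{for all $j$ and all }f\in L^2(\mathbb T).$$

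*Proof.* For real $f_1,\dots,f_N\in L^2(\mathbb T)$, put $\mathcal N=\|\sum_jf_j\circ\pi_j\|_{L^2(Z)}$. By the Hahn–Banach theorem, it suffices to prove
$$\Big|\sum_j\int(v_j''+Ev_j)f_j\Big|\lesssim b\,\mathcal N. \tag{18}$$

*Step 1: averaging over blocks.* For $x\in\mathbb T$, let $F_{i,j}(x)$ and $\mathrm{Var}_{i,j}(x)$ be the mean and variance of $f_j$ on the finite set $\{t\in U_{i,j}:b^it=x\}$.

Fix $\zeta\in\mathbb T^2$ and choose $z$ uniformly among the solutions of $b^iz=\zeta$. The variables $\pi_jz$ are uniform on $\{t:b^it=\pi_j\zeta\}$. They are pairwise independent, because $b$ is coprime to the determinants. Apply Lemma 9 and integrate over $\zeta\in Y_i$:
$$\int_{Y_i}\Big[\Big(\sum_jF_{i,j}(\pi_j\zeta)\Big)^2+\sum_j\mathrm{Var}_{i,j}(\pi_j\zeta)\Big]d\zeta\le4\mathcal N^2. \tag{19}$$

For active $j$ and $|t|<3$, define
$$G_{i,j}(t)=\frac1{\#\Gamma_j}\sum_{\gamma\in\Gamma_j}\Big(F_{i,j}\big(\gamma+\lambda(12+t)\big)-F_{i,j}\big(\gamma+\lambda(4+t)\big)\Big).$$
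There are $b^i|U_{i,j}|Q/K_j$ blocks of level $i$ in direction $j$. By (13),
$$\sum_j\int(v_j''+Ev_j)f_j=\sum_{i=1}^m\kappa_i\int_{-3}^3(\psi''+E\ell_i^2\psi)\sum_{j\text{ active}}G_{i,j}. \tag{20}$$

*Step 2: ordinary sites.* Fix a relation. Restrict (19) to its site, and average $\sum_jF_{i,j}\circ\pi_j$ over the centres $\mathcal C(x)$ using (15). Do the same for the relation with reversed signs, and subtract. The inactive terms and the terms with $\sigma_\nu=0$ cancel. This leaves
$$\Big\|\sum_\nu\sigma_\nu\sum_{j\in J_\nu}G_{i,j}(s_\nu+\pi_jy)\Big\|_{L^2(\Pi_\varrho)}\lesssim\mathcal N. \tag{21}$$

Apply this first to the relations $\psi(s+t)-\psi(s+t)=0$ in which $(s-\varrho,s+\varrho)$ is a whole piece. Let $\mathcal P$ be the finite-dimensional space of functions that are polynomials of degree at most $N$ on each piece. Lemma 8 gives $\tilde G_{i,j}\in\mathcal P$ with
$$\|G_{i,j}-\tilde G_{i,j}\|_{L^2(-3,3)}\lesssim\mathcal N.$$
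Put $g_i=\sum_{j\text{ active}}\tilde G_{i,j}$.

For a general relation, replace $G$ by $\tilde G$ in (21). The expression is now a polynomial in $y$ of bounded degree, so its value at $y=0$ is $O(\mathcal N)$. Summing over the $r$ cyclic permutations of the relation gives
$$\sum_\nu\sigma_\nu g_i(s_\nu)=O(\mathcal N)\qquad\text{for every relation}. \tag{22}$$

Suppose $g\in\mathcal P$ makes all the left sides of (22) vanish. Translating (11) by any $t\in H^{-1}\mathbb Z$ with $|t|\le1/8$ gives relations of radius $1/8$. So $g$ satisfies (11) at $2N+1$ values of $t$, and hence for all $|t|<1/4$. The first identity forces $g$ to have degree at most two on $(-1,1)$. The other four determine $g$ on the remaining pieces. Since $\psi,\psi',\psi''$ satisfy (11) and span the quadratics on $(-1,1)$, the function $g$ is a linear combination of them.

By finite-dimensional linear algebra, (22) therefore implies
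$$g_i=A_i\psi+B_i\psi'+C_i\psi''+O(\mathcal N)\quad\text{in }\mathcal P \tag{23}$$
for some real numbers $A_i,B_i,C_i$. In particular, $g_i(0)=2C_i+O(\mathcal N)$ and $g_i''(0)=2A_i+O(\mathcal N)$.

*Step 3: terminal sites.* The same averaging and subtraction on the two terminal sites gives
$$\Big\|\sum_{j\text{ active}}G_{m,j}(\pi_jy)\Big\|_{L^2(\Pi_1)}\lesssim\mathcal N.$$
Replacing $G$ by $\tilde G$ and evaluating at $0$ gives $C_m=O(\mathcal N)$.

*Step 4: linking sites.* On a linking site, (19) and a change of variables give, for each centre $\zeta_*$,
$$\Big\|\sum_jF_{i,j}\big(\pi_j(\zeta_*+\lambda y/b)\big)\Big\|_{L^2(\Pi_1)}\lesssim b\,\mathcal N.$$

If $x\notin D_j$, the set defining $F_{i,j}(x)$ is contained in the set defining $F_{i+1,j}(bx)$, with relative size at least $1/b$. Hence
$$|F_{i,j}(x)-F_{i+1,j}(bx)|^2\le b\,\mathrm{Var}_{i+1,j}(bx).$$
By (16), this applies to the terms with $j\in J_{\nu+1}$. The variances that occur have integral $O(\mathcal N^2)$ over $y\in\Pi_1$. This follows from (19) at level $i+1$, on the ordinary sites of $\psi(t)-\psi(t)=0$ with $\varrho=1$.

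Replace these terms by $F_{i+1,j}$, average over $\zeta_*$, and subtract the case $\sigma=-1$ from the case $\sigma=1$. Then replace $G$ by $\tilde G$, at a cost of $O(b^{1/2}\mathcal N)$. We obtain
$$\Big\|\sum_{j\in J_\nu}\tilde G_{i,j}(\pi_jy/b)-\sum_{j\in J_{\nu+1}}\tilde G_{i+1,j}(\pi_jy)\Big\|_{L^2(\Pi_1)}\lesssim b\,\mathcal N.$$
Evaluate this polynomial and its Laplacian at $y=0$, and sum over $\nu$. Since all $|a_j|=R$,
$$g_i(0)-g_{i+1}(0)=O(b\mathcal N),\qquad b^{-2}g_i''(0)-g_{i+1}''(0)=O(b\mathcal N).$$
Together with Step 3, this gives
$$C_i=O(b\mathcal N),\qquad A_i=b^{-2(i-1)}A_1+O(b\mathcal N).$$

*Step 5: conclusion.* Insert (23) into (20). The terms $B_i\psi'$ contribute zero by parity. Since $E\ell_i^2=O(1)$, the result is
$$\sum_ie_iA_i+O(b\mathcal N)=b^2A_1\sum_ib^{-2i}e_i+O(b\mathcal N).$$
The last sum vanishes by (14). This proves (18). ∎

### 5.5 The quasimode

Set
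$$M=b^{2m+1},\qquad\rho=M^{-1/m},\qquad q^2=R^2(4\pi^2M^2+E).$$
Then $M\le q\lesssim M$ and $\ell^2\asymp b/M$. Define
$$\Omega'=\{z:\operatorname{dist}(z,Z)\le\ell,\ \operatorname{dist}(Mz,\mathbb Z^2)\le\rho\},$$
and define $\Omega$ in the same way with $2\ell$ and $2\rho$. Then $\operatorname{dist}(\Omega',\Omega^c)\ge\rho/M\ge q^{-1-1/m}$. Also $\pi_j\Omega\subset T_j$, because points of $\pi_jZ$ have block coordinate in $[1,15]$ and $2R\ell=\ell_m$.

Let $\phi$ be a smooth radial probability density supported in the unit disc, and let $\phi_\ell=\ell^{-2}\phi(\cdot/\ell)$. With $c$ from Lemma 10, put
$$V_j=(v_j\circ\pi_j)*\phi_\ell,\qquad h_j=\big((v_j''+Ev_j)\circ\pi_j\big)*\phi_\ell,\qquad\tilde c=c*\phi_\ell,$$
and
$$u_0(z)=\sum_jV_j(z)\cos(2\pi Ma_j\cdot z).$$
The function $u_0$ is supported in $\Sigma$. Since $a_j\cdot\nabla V_j=0$,
$$(-\Delta-q^2)u_0=-R^2\sum_jh_j\cos(2\pi Ma_j\cdot z).$$

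Because $\ell\sqrt M\asymp b^{1/2}$, truncating $V_j$, $h_j$ or $\tilde c$ to the modes $e^{2\pi ik\cdot z}$ with $|k|\le\sqrt M$ changes it by $O(q^{-\infty})$. The terms of $u_0$ are therefore orthogonal up to $O(q^{-\infty})$. Since $V_j=v_j\circ\pi_j+O(\ell)$, we get $\|u_0\|\gtrsim b^{-2}$.

For $z\in\Omega$, write $Mz\equiv Y\pmod{\mathbb Z^2}$ with $|Y|\le2\rho$. Then $\cos(2\pi a_j\cdot Y)=p_Y(a_j)+O(\rho^m)$, where $p_Y$ is a polynomial of degree at most $m$ with bounded coefficients. By (17),
$$\sup_\Omega|u_0|\lesssim\ell^2+\rho^m\lesssim b/M. \tag{24}$$

Since $\phi$ is radial, the periodization of $\phi_\rho$ has the same Fourier coefficient, $1+o(1)$, at every $\pm a_j$. Divide by this coefficient and call the result $\chi$. Then
$$\chi(Y)=2\sum_j\cos(2\pi a_j\cdot Y)+\chi^\flat(Y),$$
where $\chi^\flat$ has no modes on $|a|=R$ and $\|\chi^\flat\|_\infty\lesssim\rho^{-2}$.

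Define the source
$$\Theta(z)=-\tfrac12R^2\,\tilde c(z)\chi(Mz).$$
It is supported in $\Omega'$, and $\|\Theta\|\lesssim b\rho^{-2}$. Moreover,
$$\Theta-(-\Delta-q^2)u_0=-R^2\sum_j(\tilde c-h_j)\cos(2\pi Ma_j\cdot z)-\tfrac12R^2\,\tilde c\,\chi^\flat(Mz). \tag{25}$$
By Lemma 10 and the primitivity of $a_j$, the function $\tilde c-h_j$ has no modes $k$ with $a_j\cdot k=0$.

Truncate $\tilde c$ and $h_j$ in (25) to $|k|\le\sqrt M$. The right side then has only frequencies $2\pi(Ma+k)$ of two kinds:

- If $|a|\ne R$, then $\big||Ma+k|^2-M^2R^2\big|\gtrsim M^2$.
- If $|a|=R$, then $a\cdot k\ne0$, so $\big||Ma+k|^2-M^2R^2\big|\ge2M-|k|^2\ge M$.

Since $E=o(M)$, the operator $-\Delta-q^2$ has an inverse of norm $O(1/M)$ on these frequencies. Thus there is $u_1$ such that $u=u_0+u_1$ satisfies
$$(-\Delta-q^2)u=\Theta+O_{L^2}(q^{-\infty}),\qquad\|u_1\|\lesssim b\rho^{-2}/M.$$
In particular, $\|u\|\gtrsim b^{-2}$.

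Let $W$ and $\tau$ be as in Proposition 5. Since $W\ge\tau$ on $\Omega'$, we can write $\Theta=\sqrt{qW}\,g$ with
$$\|g\|\lesssim b\rho^{-2}(\tau q)^{-1/2}.$$
Since $W\le1$ everywhere and $W=0$ on $\Sigma\setminus\Omega$, (24) gives
$$\|\sqrt{qW}u\|\le\sqrt q\,\big(\|u_0\|_{L^2(\Omega)}+\|u_1\|\big)\lesssim b\rho^{-2}q^{-1/2}.$$
Lemma 6 now yields
$$b^{-2}\lesssim\mathcal R_W(q)\,O(q^{-\infty})+\mathcal R_W(q)^{1/2}\,b\rho^{-2}(\tau q)^{-1/2},$$
with constants independent of $W$ and $\tau$. Consequently,
$$\mathcal R_W(q)\gtrsim\tau q\,b^{-6}\rho^4\asymp\tau q^{\,1-\frac6{2m+1}-\frac4m}.$$
For large $b$ this exceeds $\tau q^{1-7/m}$. This proves Proposition 5, and completes the proofs of Theorems 1 and 2. ∎
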